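\documentclass[11pt]{amsart}
\usepackage{fullpage,cite,hyperref,enumitem}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\epsi}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\psio}{\psi_{\mathrm{or}}}
\newcommand{\psiu}{\psi_{\mathrm{un}}}

\begin{document}
\title{Linear nullcobordisms in the absence of expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Summary}

The $O(V^{1+\epsi})$ bound of Manin and Weinberger \cite{MW} on the size of a
nullcobordism can be replaced by the linear bound conjectured by Gromov
\cite{GrQHT}, as long as the manifold contains no large, even weak, expanders:

\begin{thmA}\label{thm:main}
  Let $M$ be a closed nullcobordant Riemannian $n$-manifold of bounded geometry
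  and volume $V$.  Suppose that for some $p>3$, every subgraph of the net graph of
  $M$ with $s\geq2$ vertices has Cheeger constant at most $A(\log s)^{-p}$.  Then
  $M$ has a filling of complexity at most $C(n,p,A)V$.
\end{thmA}

Cobordism may be oriented or unoriented here, and in the unoriented case $p>2$ is
enough.  \emph{Bounded geometry} means sectional curvature in $[-1,1]$,
injectivity radius at least $1$, and a product collar of width $1$ along any
boundary.  The \emph{complexity} of a manifold is the infimal volume of such a
metric.  The \emph{net graph} has as vertices a maximal $1$-separated subset, with
points at distance at most $3$ joined by an edge.  The Cheeger constant of a graph
is the least ratio $|\partial S|/|S|$, where $S$ is a nonempty set of at most half
the vertices and $\partial S$ is the set of edges leaving it.  In all our fillings
the boundary metric is uniformly bilipschitz to the given one.

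Manin and Weinberger suggested that expanders might be relevant to a
counterexample to the conjecture.  By Theorem \ref{thm:main}, every sequence of
counterexamples must contain arbitrarily large subgraphs whose expansion decays at
most polylogarithmically.  This rules out several natural classes.  Call a
submanifold \emph{$1$-thick} if the exponential map embeds its unit normal disk
bundle, and write $\ell=\log(V+16)$.

\begin{thmA}\label{thm:classes}
  Let $M$ be a closed nullcobordant Riemannian $n$-manifold of volume $V$.
  \begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
  \item If $M$ has bounded geometry and balls of radius $r\geq1$ have volume at
    most $\exp(Ar^\beta)$, where $0<\beta<1/3$, then $M$ has a filling of
    complexity at most $C(n,\beta,A)V$.  This covers polynomial growth, and in
    particular nonnegative Ricci curvature.
  \item If $M$ is a $1$-thick submanifold of $\RR^N$ or $\mathbb H^N$, then it has
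    a filling of complexity at most $C(N)V$.
  \item If $M$ is a $1$-thick submanifold of a symmetric space $S$ of noncompact
    type, then it has a filling of complexity at most $C(S)V\ell$.  In the
    unoriented case, $C(S)V(\log\ell)^{n+2}$ suffices.
  \end{enumerate}
\end{thmA}

For comparison, the bound in \cite{MW} for a $1$-thick submanifold of an $R$-ball
in $\RR^N$ is $CR^{N+1}$, or $CR^N$ in the unoriented case.  In (ii) we always
have $V\leq CR^N$, and the radius plays no role.

Both theorems are cases of one estimate which applies to every manifold.  Say that
a graph is \emph{$(\alpha,A)$-fragile} if, given any finite set $S$ of vertices
and any integer $j\geq1$, one can delete at most $Aj^{-\alpha}|S|$ vertices from
$S$ so that the rest of $S$ spans a graph whose components have at most $2^j$
vertices.  This is a quantitative, hereditary form of hyperfiniteness.  Every
graph is $(0,1)$-fragile.  Put
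\[
  \psio=\begin{cases}
    1&\alpha>2,\\ \log\ell&\alpha=2,\\ \ell^{2-\alpha}&1\leq\alpha<2,\\
    \ell^{1+n(1-\alpha)}&0\leq\alpha<1,
  \end{cases}
  \qquad\qquad
  \psiu=\begin{cases}
    1&\alpha>1,\\ \ell^{n(1-\alpha)}(\log\ell)^{n+2}&0\leq\alpha\leq1.
  \end{cases}
\]

\begin{thmA}\label{thm:general}
  Let $M$ be a closed nullcobordant $n$-manifold of bounded geometry and volume
  $V$ whose net graph is $(\alpha,A)$-fragile.  Then $M$ has a filling of
  complexity at most $C(n,\alpha,A)V\psio$ in the oriented case, and at most
  $C(n,\alpha,A)V\psiu$ in the unoriented case.
\end{thmA}

Taking $\alpha=0$, every nullcobordant manifold of complexity $V$ has a filling of
complexity $O(V\ell^{n+1})$.

The proof keeps the Pontryagin--Thom construction, but carries it out in an
ambient space built for $M$ rather than in a sphere:
\begin{enumerate}
\item Fragility lets us collapse a triangulation $X$ of $M$ to a point through a
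  sequence of quotients with fewer and fewer simplices.
\item The mapping telescope of this sequence is small and contractible, but has
  vertices of huge degree.  We remove these at a cost logarithmic in the degree.
\item We thicken the resulting complex to a flat manifold containing $M$, and
  deform the Thom map there with bounded Lipschitz constant.
\end{enumerate}
Step (3) gives a criterion which does not mention fragility.  Its terms are
defined at the start of \S\ref{S:degree}.

\begin{thmA}\label{thm:thom}
  Let $M$ be a closed nullcobordant $n$-manifold of bounded geometry, let $X$ be a
  uniform triangulation of $M$, and let $f:X\to Y$ be a uniform nullhomotopic map
  to a complex of bounded degree.  In the oriented case, assume also that $Y$ is
  contractible and that $f$ has bounded fillings.  Then $M$ has a filling whose
  complexity is at most a constant times the number of cells of $Y$.
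\end{thmA}

\subsection*{Earlier work}
A polynomial bound was proved by Chambers, Dotterrer, Manin and Weinberger
\cite{CDMW}, after a quadratic one for $3$-manifolds by Costantino and Thurston
\cite{CoTh}.  The $V^{1+\epsi}$ bound of \cite{MW} was extended to PL manifolds of
bounded geometry in \cite{MWPL}, and is still the bound quoted in \cite{Lim}.
Linear bounds are known for filling $2$-spheres \cite[\S$5\frac57$]{GrPC}, and for
the different problem of bordism over a group to a trivial end \cite{ChaLim,Lim}.

Theorem \ref{thm:thom} adapts the quantitative obstruction theory of
Ferry--Weinberger \cite{FW} and of \cite{CDMW}, including the latter's device of
rounding a real cochain.  The constructions in \S\ref{S:degree} are topological
versions of range trees \cite{Ben} and fat trees \cite{Lei}.  For graphs, related
logarithmic costs appear in the thick embeddings of \cite{BHGP} and in the killing
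of fundamental groups in \cite{FH}.  Cutting a graph into small pieces by
recursive separation goes back to Lipton and Tarjan \cite{LT}.

\subsection*{What about expanders?}
We do not settle Gromov's conjecture in general.  For arbitrary manifolds a power
of $\log V$ remains, and we have no superlinear lower bound.

Expansion alone is not an obstruction, at least for unoriented cobordism.  Let
$M=M_k\to\cdots\to M_0$ be a tower of coverings with degrees between $2$ and $D$.
Its mapping telescope, with a cone attached to $M_0$, is contractible, has bounded
degree and has $O(V)$ cells.  So if $M$ bounds, Theorem \ref{thm:thom} gives an
unoriented filling of complexity at most $C(M_0,D)V$, although such towers can be
expanders.  The natural remaining test cases are random manifolds, starting with a
random triangulated surface whose metric is prescribed.

\section{Complexes of bounded degree}\label{S:degree}

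A \emph{complex} is a finite simplicial or cubical complex with unit cells.  We
write $|Y|$ for the number of cells of $Y$.  Its \emph{degree} is the largest
number of cells at a vertex.  The words ``bounded'' and ``uniform'' and the sign
$\lesssim$ refer to constants which depend only on $n$ and on the parameters and
bounds in the statement being proved.

A map between complexes of bounded degree is \emph{uniform} if its Lipschitz
constant is bounded and the preimage of each cell meets boundedly many cells.  By
simplicial approximation on a bounded subdivision, uniform maps and homotopies
induce chain maps and chain homotopies which are bounded in the sup norm.  A
uniform map $f:X\to Y$ \emph{has bounded fillings} if for every real cycle $z$ of
positive dimension in $X$ we have $f_\#z=\partial c$ for a real chain $c$ with
$\|c\|_\infty\lesssim\|z\|_\infty$.

Every closed $n$-manifold of bounded geometry and volume $V$ is uniformly
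bilipschitz to a simplicial complex of bounded degree with $\lesssim V$ vertices;
see \cite[Thm.~C]{MW}, which rests on \cite{BDG}.  We call this a \emph{uniform
triangulation}.

Our first tool bounds the degree of an arbitrary complex $K$.  For a vertex $u$,
let $\lambda(u)$ be $1$ plus the base $2$ logarithm of the number of vertices
within distance $2$ of $u$.  For a simplex $\sigma$, let
$\lambda(\sigma)=\max_{u\in\sigma}\lambda(u)$.  Let $T$ be the infinite rooted
binary tree, whose vertices are the finite binary strings.

\begin{lem}\label{lem:unfold}
  Let $K$ be a simplicial complex whose vertices are colored with $d$ colors,
  adjacent vertices differently.  There is a cubical subdivision of $K$ in which
  each $k$-simplex $\sigma$ has $\lesssim\lambda(\sigma)^k$ cells, and a homotopy
  equivalence $\pi:K\to\tilde K$ onto a cubical complex of bounded degree.  The map
  $\pi$ takes cubes isomorphically to cubes, and identifies two points only if
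  they lie in the star of a common vertex.  The constants depend only on $d$.
\end{lem}
\begin{proof}
  Label each vertex $u$ by a string consisting of $\lceil\lambda(u)\rceil$ ones, a
  zero, and $\lceil\lambda(u)\rceil$ further bits.  Choosing these bits greedily,
  we can ensure that among distinct vertices at distance at most $2$, neither label
  is a prefix of the other.  Let $\gamma_u:[0,1]\to T$ be the constant speed path
  from the root to the label of $u$.

  Realize $K$ as the space of functions $t$ from the vertices to $[0,1]$ whose
  support is a simplex and whose maximum is $1$.  It is covered by the sets
  $D_v=\{t:t(v)=1\}$.  For $v\in\sigma$, the set $D_v\cap\sigma$ is the cube
  $[0,1]^{\sigma\setminus v}$.  We subdivide it by cutting the $u$-axis at the
  times when $\gamma_u$ passes through a vertex.  This gives the stated number of
  cells.

  Define $\Phi:K\to T^d$ as follows.  The $i$th coordinate of $\Phi(t)$ is
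  $\gamma_u(t(u))$ if the support of $t$ has a vertex $u$ of color $i$, and is the
  root otherwise.  Identify $t$ with $t'$ if $\Phi(t)=\Phi(t')$ and both lie in
  some $D_v$.  In that case they lie in exactly the same sets $D_w$.  Indeed, if
  $t(w)=1$, then the label of $w$ is a prefix of the label of some $w'$ in the
  support of $t'$.  Both $w$ and $w'$ are within distance $1$ of $v$, so $w'=w$ and
  $t'(w)=1$.  Thus we have defined an equivalence relation; let
  $\pi:K\to\tilde K$ be the quotient.

  Each $\pi(D_v)$ is identified with the subcomplex $\Phi(D_v)$ of $T^d$, and each
  point lies in at most $d$ of these sets.  Hence $\tilde K$ has bounded degree.
  The set $D_\rho=\bigcap_{v\in\rho}D_v$ is nonempty exactly when $\rho$ is a
  simplex, and it is then contractible.  So is
  $\bigcap_{v\in\rho}\pi(D_v)=\pi(D_\rho)\cong\Phi(D_\rho)$, since we can slide
  every coordinate whose color does not occur in $\rho$ to the root.  By the
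  gluing lemma, $\pi$ is a homotopy equivalence.
\end{proof}

We call $\tilde K$ the \emph{unfolding} of $K$.  Most of it does not branch, and in
the unoriented case this will save a logarithm.  Say that two vertices of
$\tilde K$ are \emph{alike} if they lie in the images of exactly the same closed
simplices of $K$.

\begin{lem}\label{lem:alike}
  For each vertex $v$ of $K$, the number of edges of $\pi(D_v)$ whose ends are not
  alike is $\lesssim\sum\lambda(\sigma)^{\dim\sigma-1}$, where the sum is over the
  simplices $\sigma\ni v$ of positive dimension.
\end{lem}
\begin{proof}
  Fix a color other than that of $v$, and fix vertices of $T$ in all the other
  coordinates.  The resulting slice of $\Phi(D_v)$, if nonempty, is a subtree $R$
  of $T$ containing the root.  Every edge of $\pi(D_v)$ lies in such a tree.

  Let $x$ be a vertex of $R$ other than the root, and suppose $x=\pi(t)$ with $t$
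  in a simplex $\sigma$.  Then $\sigma$ contains $v$ and a vertex $w$ of the chosen
  color.  By varying $t(w)$ we see that $\pi(\sigma)$ contains the whole path in
  $R$ from the root to the label of $w$.  This label is a leaf of $R$, by the
  choice of labels.  It follows that if $x$ has exactly one child, then $x$ and
  its child are alike.  So $R$ has at most twice as many edges with unlike ends as
  it has leaves.

  Each leaf lies in $\pi(D_v\cap D_w)$ for some $w\neq v$, and is a leaf of at most
  $d$ such trees.  Finally, $D_v\cap D_w\cap\sigma$ has
  $\lesssim\lambda(\sigma)^{\dim\sigma-1}$ vertices.
\end{proof}

In the oriented case we need room for chains with large coefficients.

\begin{lem}\label{lem:fat}
  Let $Y$ be a cubical complex of bounded degree, and $w$ a nonnegative function on
  its cells.  There is a complex $Y'$ of bounded degree which deformation retracts
  to $Y$, has $|Y'|\lesssim|Y|+\sum_\sigma w(\sigma)$, and has the following
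  property.  If $c$ is a real chain in $Y$ with $|c|\leq w$ on every cell and
  $\|\partial c\|_\infty\lesssim1$, then $\partial c=\partial c'$ for a chain $c'$
  in $Y'$ with $\|c'\|_\infty\lesssim1$.
\end{lem}
\begin{proof}
  Let $b(\sigma)$ be the least integer $b\geq0$ with $2^b\geq w(\sigma)$, and let
  $T_b$ be the part of $T$ of depth at most $b$.  Let $Y'\subset T\times Y$ be the
  union of the sets $T_{b(\sigma)}\times\sigma$ over all closed cells, and identify
  $Y$ with $T_0\times Y$.  Only the last property needs proof.

  Let $u_i$ be the $0$-chain with coefficient $2^{-i}$ at each vertex of depth $i$.
  Let $e_i$ be the $1$-chain with coefficient $2^{-i-1}$ on each edge from depth
  $i$ to depth $i+1$, so that $\partial e_i=u_{i+1}-u_i$.  Write $c_i$,
  $c_{\leq i}$ and $c_{>i}$ for the parts of $c$ on which $b=i$, $b\leq i$ and
  $b>i$.  Then
  \[
    c'=\sum_{i\geq0}u_i\times c_i-\sum_{i\geq0}e_i\times\partial c_{>i}
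  \]
  is a chain in $Y'$, and its boundary telescopes to $u_0\times\partial c$.  The
  first sum has coefficients at most $1$.  The second has bounded coefficients
  because $\partial c_{>i}=\partial c-\partial c_{\leq i}$ has coefficients
  $\lesssim2^i$.
\end{proof}

\section{Contracting fragile complexes}\label{S:contract}

We now carry out steps (1) and (2).

\begin{thm}\label{thm:contract}
  Let $X$ be an $n$-dimensional simplicial complex of bounded degree with $V$
  vertices, whose $1$-skeleton is $(\alpha,A)$-fragile.  Then there are:
  \begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
  \item a uniform map with bounded fillings from $X$ to a contractible complex of
    bounded degree with $\lesssim V\psio$ cells;
  \item a uniform nullhomotopic map from $X$ to a connected complex of bounded
    degree with $\lesssim V\psiu$ cells.
  \end{enumerate}
\end{thm}
\begin{proof}
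  We may assume that $X$ is connected: otherwise treat the components separately
  and join the targets in a row by edges.  Let $L$ bound the number of vertices in
  a closed star.  Fix an integer $R\geq2$, with $R^\alpha\geq2L$ if $\alpha>0$.
  Put $j_i=R^i$, and let $r\geq1$ be least with $2^{j_r}\geq V$.  Thus
  $j_r\lesssim\ell$ and $r\lesssim\log\ell$.  Let $X'$ be the barycentric
  subdivision of $X$.

  The reason that the thresholds for $\alpha$ do not depend on $n$ is the exponent
  $\alpha k$ in the following lemma.

  \begin{lem}\label{lem:coarsen}
    There are surjective simplicial maps
    $X'=N_0\to N_1\to\cdots\to N_r=\mathrm{pt}$ such that for each $i$:
    \begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
    \item each vertex of $N_i$ is the image of $\lesssim2^{j_i}$ vertices of $X'$;
    \item for $1\leq k\leq n$, only $\lesssim Vj_i^{-\alpha k}$ of the
      $k$-simplices of $X'$ map onto $k$-simplices of $N_i$.
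    \end{enumerate}
  \end{lem}
  \begin{proof}
    For $1\leq i\leq r$ we define sets
    $S^i_0\supseteq S^i_1\supseteq\cdots\supseteq S^i_n$ of vertices of $X$, by
    downward induction on $i$ and upward induction on $k$.  Let $S^i_0$ be the set
    of all vertices, and let $S^r_k=\emptyset$ for $k\geq1$.  For $i<r$, let
    $S^i_{k+1}$ be the union of:
    \begin{itemize}
    \item the vertices deleted when fragility is applied to $S^i_k$ with $j=j_i$;
    \item the vertices of $S^{i+1}_{k+1}$ and all their neighbors.
    \end{itemize}
    The sets are nested by induction.  Writing $g_i=Aj_i^{-\alpha}$, we have
    \[
      |S^i_{k+1}|\leq g_i|S^i_k|+L|S^{i+1}_{k+1}|.
    \]
    If $\alpha>0$, then $g_{i+1}\leq g_i/2L$, and induction gives
    $|S^i_k|\leq(2g_i)^kV$.  So $|S^i_k|\lesssim Vj_i^{-\alpha k}$, and this is
    also true when $\alpha=0$.

    The \emph{pieces of scale $i$} are the components of the graphs spanned by
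    $S^i_k\setminus S^i_{k+1}$ for $k<n$, together with the individual vertices of
    $S^i_n$.  They partition the vertices of $X$ into sets of size at most
    $2^{j_i}$, and there is only one piece of scale $r$.  For a simplex $\sigma$ of
    $X$, let $P_i(\sigma)$ be the set of pieces of scale $i$ which it meets.  The
    vertices of $X'$ are the simplices of $X$.  Let $N_i$ be the image of $X'$ when
    we identify $\sigma$ with $\sigma'$ whenever $P_m(\sigma)=P_m(\sigma')$ for all
    $m\geq i$.  These quotients are nested and satisfy (a).

    For (b), which is trivial when $i=0$, suppose that the terms of a flag
    $\sigma_0\subset\cdots\subset\sigma_k=\sigma$ have distinct images in $N_i$.
    The sets $P_m$ can only grow along the flag, and at each step one of them does.
    Therefore
    \begin{equation}\label{eq:order}
      \sum_{m=i}^r\bigl(|P_m(\sigma)|-1\bigr)\geq k.
    \end{equation}
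    It is enough to show that $\sigma$ meets $S^i_k$.  We may assume that it misses
    $S^i_n$, and hence misses $S^m_n$ for all $m\geq i$.  Let $h_m(v)$ be the
    largest $h$ with $v\in S^m_h$.  Two vertices of $\sigma$ with the same value of
    $h_m$ are adjacent, so they lie in the same piece of scale $m$.  Also
    $\min_\sigma h_m\geq\max_\sigma h_{m+1}$, because we included neighbors in the
    definition.  Hence for $i\leq m<r$,
    \[
      |P_m(\sigma)|-1\leq\max_\sigma h_m-\max_\sigma h_{m+1}.
    \]
    The term $m=r$ of \eqref{eq:order} vanishes, so summing gives
    $\max_\sigma h_i\geq k$.
  \end{proof}

  Next we form the telescope.  Write $q:N_i\to N_{i+1}$ for the maps just
  constructed.  Order the simplices of $N_i\sqcup N_{i+1}$ by inclusion, and in
  addition put $\tau'<\tau$ when $\tau\in N_i$ and $\tau'\subseteq q(\tau)$.  Let
  $C_i$ be the order complex of this poset.  It contains the barycentric
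  subdivisions of $N_i$ and $N_{i+1}$, and it deformation retracts to the latter
  via $\tau\mapsto q(\tau)$.  Thus $K=C_0\cup\cdots\cup C_{r-1}$ is a contractible
  complex containing a bounded subdivision of $X$.  We call the simplices of $N_i$
  the vertices of $K$ of \emph{level} $i$.

  Color the vertices of $K$ by their dimension and the parity of their level, and
  let $\pi:K\to\tilde K$ be the unfolding.  By (a), a vertex of level $i$ has
  $\lesssim2^{j_i}$ neighbors.  Since $j_{i+1}=Rj_i$, we get $\lambda\lesssim j_i$
  on $C_i$.  In particular $\pi|_X$ is uniform.

  For a $k$-simplex $\tau$ of $N_i$ with $i<r$, let $C(\tau)\subseteq C_i$ be
  spanned by the elements $\leq\tau$.  This is a cone of bounded size.  Its
  dimension is at most $k+1$: if $\tau_0$ is the least element of a chain which
  lies in $N_i$, then at most $k-\dim\tau_0+1$ elements of the chain lie in $N_i$,
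  and at most $\dim\tau_0+1$ lie in $N_{i+1}$.  These cones cover $K$.  Since $N_i$
  is connected, it has at most one more vertex than it has edges.  So (b) and Lemma
  \ref{lem:unfold} give
  \begin{equation}\label{eq:size}
    |\tilde K|\lesssim\sum_{i<r}\Bigl(j_i+V\sum_{k=1}^nj_i^{\,k+1-\alpha k}\Bigr)
    \lesssim V\psio.
  \end{equation}

  We prove (i).  By acyclic carriers, there are chains $P\tau$ in $C(\tau)$ with
  bounded coefficients such that $\partial P+P\partial=\mathrm{id}-q_\#$, where
  subdivision is understood.  Let $z$ be a real $k$-cycle in $X'$ with $k\geq1$ and
  $\|z\|_\infty\leq1$, and let $z_i$ be its image in $N_i$.  Since $z_r=0$, the
  chain $c=\sum_{i<r}\pi_\#Pz_i$ has boundary $\pi_\#z$.  The coefficient of $\tau$
  in $z_i$ is at most $m(\tau)$ in absolute value, where $m(\tau)$ is the number of
  $k$-simplices of $X'$ which map onto $\tau$.  Hence on every cell,
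  \[
    |c|\leq w:=\sum_{i<r}\ \sum_{\tau\in N_i,\ \dim\tau\geq1}m(\tau)\,|\pi_\#P\tau|.
  \]
  The function $w$ does not depend on $z$, and by (b) its sum also obeys the bound
  \eqref{eq:size}.  Applying Lemma \ref{lem:fat} to $\tilde K$ and $w$ proves (i).

  For (ii), triangulate each cube of $\tilde K$ by its monotone chains of vertices.
  Let $Y_1$ be the simplicial complex obtained as the image when alike vertices are
  identified.  It is connected and has dimension at most $n+1$.  Assign to each of
  its vertices a level $i$ such that the corresponding class of alike vertices lies
  in $\pi(C_i)$.  The levels of adjacent vertices differ by a bounded amount.

  Every simplex of $Y_1$ of positive dimension comes from a cube which has an edge
  with unlike ends.  By Lemma \ref{lem:alike} and (b), the number of simplices of
  $Y_1$ with a vertex of level $i$ is therefore
  $\lesssim1+V\sum_{k=1}^nj_i^{k(1-\alpha)}$.  A class of level $i$ lies in the
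  image of a single simplex of $C_i$, so it has $\lesssim j_i^{n+1}$ elements, and
  the corresponding vertex lies in $\lesssim j_i^{n+1}$ simplices of $Y_1$.  Thus in
  the barycentric subdivision of $Y_1$ we have $\lambda\lesssim1+i$ at level $i$.
  Color this subdivision by dimension, and let $Y$ be its unfolding.  Then
  \[
    |Y|\lesssim\sum_{i<r}(1+i)^{n+1}\Bigl(1+V\sum_{k=1}^nj_i^{k(1-\alpha)}\Bigr)
    \lesssim V\psiu.
  \]
  The composite $X\to\tilde K\to Y_1\to Y$ is nullhomotopic because $\tilde K$ is
  contractible.  It is uniform because all the degrees, label lengths and class
  sizes above are bounded at bounded levels.
\end{proof}

\section{From contractions to smooth fillings}\label{S:thom}

In this section ``uniformly smooth'' means that the derivatives of each order are
bounded.  After a uniformly bilipschitz change of metric \cite{BMR}, we may assume,
as in \cite{CDMW}, that all covariant derivatives of the curvature of $M$ are
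bounded.

\begin{proof}[Proof of Theorem \ref{thm:thom}]
  We embed $M$ in a thickening of $Y$, push its Thom map off the codimension one
  skeleton, and take a transverse preimage.  This gives a cobordism to a union of
  small manifolds, which we then fill directly.

  \smallskip\noindent\emph{The ambient manifold.}
  After subdividing boundedly and passing to a simplicial mapping cylinder, we may
  assume that $Y$ is simplicial and $f$ is the inclusion of a subcomplex.  Color
  the vertices of $Y$ with a bounded number $a$ of colors, so that vertices at
  distance at most $2$ get different colors.  This defines a simplicial map
  $\kappa:Y\to\Delta^{a-1}$ which is injective on each closed star.

  Fix a linear triangulation of a convex polytope in $\RR^a$ which has
  $\Delta^{a-1}$ as a subcomplex in its interior.  For a face $S$ of
  $\Delta^{a-1}$, let $H_S$ be the star of its barycenter in the second barycentric
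  subdivision.  Two of these sets meet only if the faces are nested.  Take a copy
  of $H_{\kappa(\sigma)}$ for each simplex $\sigma$ of $Y$, and glue the copies for
  $\sigma\subset\tau$ along $H_{\kappa(\sigma)}\cap H_{\kappa(\tau)}$.  Over each
  closed star of $Y$, the result $U_0$ is a regular neighborhood of the image of
  that star.  So $U_0$ is a compact triangulated $a$-manifold of bounded degree
  with $|U_0|\lesssim|Y|$.  It immerses in $\RR^a$, and hence is flat and
  parallelized.  It deformation retracts to $Y$, which lies at distance $\gtrsim1$
  from $\partial U_0$.

  Approximate $M\cong X\subset U_0$ closely by a uniformly smooth map $e_0$.  There
  is a bounded $\rho$ such that points at distance at least $\rho$ in $M$ have
  images at distance $\gtrsim1$.  To separate nearby points, cover $M$ by small
  coordinate balls, divided into boundedly many families, with the balls of each
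  family more than $\rho$ apart.  Each family gives a map $M\to\RR^{n+1}$, equal to
  $(\chi,\chi x)$ on each of its balls, where $x$ is the coordinate and $\chi$ is a
  cutoff function.  Scaled down and taken together, these give a uniformly smooth
  map $e_1:M\to(-\frac12,\frac12)^{b}$ which is uniformly bilipschitz on pairs of
  points at distance at most $\rho$.  Then $(e_0,e_1)$ embeds $M$ in
  \[
    U=U_0\times[-1,1]^b
  \]
  with a tubular neighborhood $\nu$ of radius $\gtrsim1$.  We may take the bounded
  number $N=a+b$ to be at least $2n+4$.

  Let $\Theta$ be the Thom space of the tautological bundle over the Grassmannian
  $G$ of $(N-n)$-planes in $\RR^{2N}$, oriented in the oriented case.  Give it a
  fixed triangulation, smooth on a disk bundle around $G$, with the base point as a
  vertex.  The Thom map $t:U\to\Theta$ of $M$, defined using a smaller tube than
  $\nu$, has bounded Lipschitz constant.  Let $t':Z\to\Theta$ be a simplicial
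  approximation on a bounded subdivision $Z$ of $U$, fine enough that $t'$ is
  constant outside $\nu$.  Order the vertices so that $t'$ is a map of simplicial
  sets.

  \smallskip\noindent\emph{A finite target.}
  The space $\Theta$ is $(N-n-1)$-connected, so below degree $N$ its rational
  Hurewicz map is an isomorphism.  Choose integral cocycles $u_i$ on $\Theta$, of
  degrees $d_i<N$, which form a basis of its reduced rational cohomology in this
  range.  In the unoriented case there are none, since the homotopy groups in this
  range are unoriented cobordism groups and are finite.  Let
  $B=\prod K(\ZZ,d_i)$ be the standard simplicial model, so that a map to $B$ is a
  tuple of normalized integral cocycles.  Factor the map given by the $u_i$ as
  \[
    \Theta\xrightarrow{\ \iota\ }E\xrightarrow{\ p\ }B,
  \]
  where $\iota$ is the $(N-1)$st Postnikov section and $p$ is a minimal Kan
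  fibration (see \cite{May} for these notions).  The fiber of $p$ is a minimal
  complex with finite homotopy groups, so it has finitely many simplices in each
  dimension.  A minimal fibration is trivial over each simplex.  Therefore $p$ is
  finite-to-one in each dimension.

  Since $f$ is nullhomotopic and $N\geq2n+4$, we can isotope $M$ into the interior
  of one $N$-simplex of $Z$.  So $t'$ is homotopic rel $\partial Z$ to a map which
  is constant outside that simplex.  As $\pi_N(E)=0$ and $E$ is Kan, there is a
  simplicial nullhomotopy $H:Z\times\Delta^1\to E$ of $\iota t'$ rel $\partial Z$.

  \begin{lem}\label{lem:round}
    We can choose $H$ so that the cocycles which make up $pH$ are bounded.
  \end{lem}
  \begin{proof}
    There is nothing to prove in the unoriented case.  In the oriented case, the
    bounded cocycle $t'^*u_i$ is Poincar\'e dual to a bounded cycle of dual cells.
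    This cycle has dimension $N-d_i\geq1$ and lies in $\nu$.  The inclusion
    $\nu\to U$ is uniformly homotopic to the composite
    $\nu\to M\cong X\to Y\to U$.  Since $f$ has bounded fillings, the cycle bounds
    a bounded real chain.  We can take this chain to consist of cells dual to
    interior simplices, since their union is a uniform deformation retract of $U$.
    Dualizing again, $t'^*u_i=\delta\gamma_i$ for a bounded real cochain $\gamma_i$
    which vanishes on $\partial Z$.

    Extend $\gamma_i$ by zero from $Z\times\{0\}$ to $Z\times\Delta^1$.  Let
    $\omega_i$ be the $i$th cocycle of $pH$, and let $Q$ be the boundary of
    $Z\times\Delta^1$.  Then $\omega_i-\delta\gamma_i$ vanishes on $Q$.  Since $Y$
    is contractible,
    \[
      H^{d_i}(Z\times\Delta^1,Q;\RR)\cong H_{N+1-d_i}(Y;\RR)=0.
    \]
    Hence $\omega_i-\delta\gamma_i=\delta\beta_i$ for a real cochain $\beta_i$
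    vanishing on $Q$.  The cocycle
    \[
      \omega_i'=\omega_i-\delta\lfloor\beta_i\rfloor
      =\delta\gamma_i+\delta\bigl(\beta_i-\lfloor\beta_i\rfloor\bigr)
    \]
    is both integral and bounded.  As maps to $B$, the tuples $(\omega_i)$ and
    $(\omega_i')$ are homotopic rel $Q$.  Lifting this homotopy through $p$, rel
    $Q$, gives the new $H$.
  \end{proof}

  There are finitely many bounded integral cocycles on a simplex of dimension at
  most $N$.  Since $p$ is finite-to-one, $H$ maps $Z^{(N-1)}\times\Delta^1$ into a
  finite subcomplex $E'\subseteq E$ of dimension at most $N$ which depends only on
  our bounds.  Enlarge $E'$ to contain $\iota(\Theta^{(N-1)})$.  The map $\iota$ is
  $N$-connected.  So there is a based map $s:E'\to\Theta$ such that $s\iota$ is
  based homotopic to the inclusion on $\Theta^{(N-1)}$.  Fix $s$ and this homotopy,
  choosing both to be Lipschitz on each simplex.

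  On $Z^{(N-1)}$ we now have homotopies
  \[
    t\simeq t'\simeq s\iota t'\simeq *
  \]
  rel $\partial Z$, the last being $sH$, and all have bounded Lipschitz constant.
  Extend them over the $N$-simplices using a fixed retraction of
  $\Delta^N\times[0,1]$ onto its bottom and sides.  We obtain a homotopy
  $F:U\times[0,1]\to\Theta$ rel $\partial U$, with bounded Lipschitz constant, such
  that $F_0=t$ and $F_1$ is constant on $Z^{(N-1)}$.

  \smallskip\noindent\emph{Transversality.}
  The preimage under $F$ of a fixed disk bundle around $G$ stays at distance
  $\gtrsim1$ from $\partial U\times[0,1]$ and from $Z^{(N-1)}\times\{1\}$.  By
  mollifying we make $F$ uniformly smooth there.  Cover this region by small balls,
  divided into boundedly many families, so that the doubled balls of each family
  are disjoint.  On each ball, let $\phi$ be the fiber component of $F$ in a local
  trivialization.

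  By Sard's theorem and the Arzel\`a--Ascoli theorem, for every $\epsi>0$ there is
  a $\delta>0$, the same for all the balls, with the following property.
  Subtracting from $\phi$ a suitable constant of norm less than $\epsi$, cut off
  within the doubled ball, makes $d\phi$ surjective with least singular value at
  least $\delta$ at every point of the ball where $|\phi|\leq\delta$.  We treat the
  families in turn, taking each $\epsi$ much smaller than the preceding values of
  $\delta$.  The map $F_0$ needs no correction.  We apply the procedure first to
  $F_1$, make $F$ stationary on fixed intervals at both ends, and then apply it in
  between.

  Now $W_1=F^{-1}(G)$ is a uniformly smooth submanifold of the flat manifold
  $U\times[0,1]$, with a tubular neighborhood of radius $\gtrsim1$ and product
  collars.  Its curvature is bounded, its injectivity radius is bounded below, and
  its volume is $\lesssim|Y|$.  It is a cobordism, oriented in the oriented case,
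  from $M$ to a manifold $M_1$.  Each component of $M_1$ lies in a single simplex of
  $Z$, and there are $\lesssim|Y|$ components.

  \smallskip\noindent\emph{The small pieces.}
  The possible components of $M_1$ form a $C^\infty$-precompact family of
  submanifolds of $\RR^N$.  So each is identified, by a diffeomorphism which is
  uniformly smooth in both directions, with one of finitely many fixed (oriented)
  manifolds $P_1,\dots,P_h$.  Consider the monoid of vectors
  $(m_1,\dots,m_h)\in\mathbb N^h$ such that $\bigsqcup m_iP_i$ is nullcobordant.  It
  is the intersection of $\mathbb N^h$ with a subgroup, so it is generated by its
  minimal nonzero elements.  By Dickson's lemma there are finitely many of these.
  Fix a filling for each.

  Since $M$ is nullcobordant, so is $M_1$.  Therefore $M_1$ bounds a disjoint union
  of $\lesssim|Y|$ of these fixed fillings.  Glue them to $W_1$, interpolating the
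  metrics along collars, and rescale by a bounded factor.  This is the required
  filling of $M$.
\end{proof}

\section{Fragile manifolds}\label{S:examples}

It remains to pass between triangulations and nets, and to verify fragility in the
cases listed in the Summary.

\begin{lem}\label{lem:fragile}
  Let $\Gamma$ be a graph of bounded degree and let $\alpha>0$.  Each of the
  following conditions implies that $\Gamma$ is $(\alpha,A')$-fragile for some
  bounded $A'$.
  \begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
  \item There is a map from the vertices of $\Gamma$ to those of an
    $(\alpha,A)$-fragile graph of bounded degree, with fibers of bounded size, which
    takes adjacent vertices to vertices at bounded distance.
  \item Every subgraph with $s\geq2$ vertices has Cheeger constant at most
    $A(\log s)^{-\alpha-1}$.
  \item Balls of radius $\rho\geq1$ have at most $\exp(A\rho^\beta)$ vertices,
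    where $\beta=1/(1+\alpha)$.
  \item We have $\alpha=1$, and for every $\rho\geq1$ the vertices are covered by
    boundedly many families of sets of diameter $\lesssim\rho$, with distinct sets
    of each family more than $\rho$ apart.
  \end{enumerate}
\end{lem}
\begin{proof}
  Fix $S$ and $j$.  We may assume that $j$ is large, since for bounded $j$ we can
  delete all of $S$.

  (a) Let $\rho$ bound the distance between images of adjacent vertices, and let
  $2^c$ bound the size of the fibers.  Apply fragility with parameter $j-c$ to the
  $\rho$-neighborhood of the image of $S$.  Delete from $S$ the vertices which map
  within $\rho$ of a deleted vertex.  Each remaining component then maps into a
  single remaining component of the target.

  (b) As long as some piece $P$ of $S$ has more than $2^j$ vertices, split off a set
  $P'$ of at most half of them by cutting
  $\lesssim|P'|(\log|P|)^{-\alpha-1}$ edges.  Charge these edges equally to the
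  vertices of $P'$.  Each vertex is charged at most once for each value of
  $\lfloor\log_2|P|\rfloor$, so its total charge is
  $\lesssim\sum_{i\geq j}i^{-\alpha-1}\lesssim j^{-\alpha}$.  Delete one end of each
  cut edge.

  (c) Choose an integer $\rho\gtrsim j^{1+\alpha}$ such that balls of radius $\rho$
  have at most $2^j$ vertices.  Let $B_t$ be the ball of radius $t$ about some
  vertex in the graph spanned by $S$.  For some $t<\rho$ we have
  $|B_{t+1}|\leq2^{j/\rho}|B_t|$, and so
  $|B_{t+1}\setminus B_t|\lesssim j^{-\alpha}|B_t|$.  Delete
  $B_{t+1}\setminus B_t$, set $B_t$ aside, and repeat with the rest of $S$.

  (d) For each family, choose an integer $1\leq t<\rho/3$ such that
  $\lesssim|S|/\rho$ vertices of $S$ lie at distance exactly $t$ from the union of
  the family, and delete those vertices.  A remaining component meets some set of
  some family, and cannot leave the $(\rho/3)$-neighborhood of that set.  So it has
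  at most $e^{C\rho}$ vertices, where $C$ is bounded.  Take $\rho$ to be a small
  constant times $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
  Let $X$ be a uniform triangulation of $M$.  Send each of its vertices to a nearest
  point of the net.  By Lemma \ref{lem:fragile}(a), the $1$-skeleton of $X$ is
  $(\alpha,A')$-fragile; for $\alpha=0$ this is automatic.  Now combine Theorem
  \ref{thm:thom} with Theorem \ref{thm:contract}, using part (i) in the oriented
  case and part (ii) in the unoriented case.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:classes}]
  Theorem \ref{thm:main} follows from Theorem \ref{thm:general} and Lemma
  \ref{lem:fragile}(b) with $\alpha=p-1$.  Theorem \ref{thm:classes}(i) follows in
  the same way from part (c), since $\alpha=1/\beta-1>2$.  Nonnegative Ricci
  curvature gives polynomial growth by the Bishop--Gromov inequality.

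  In (ii) and (iii), thickness bounds the second fundamental form of $M$ and the
  volume of $M$ in each ambient unit ball.  So after a bounded rescaling $M$ has
  bounded geometry, and its net graph maps to a net graph of the ambient space as
  in Lemma \ref{lem:fragile}(a).  It remains to check that the ambient net is
  fragile.

  For $\RR^N$, part (c) applies with $\alpha=3$.  For $\mathbb H^N$, every subgraph
  of a net with $s$ vertices can be cut into components of size at most $s/2$ by
  deleting $O(s^{1-1/N})$ vertices; Benjamini, Schramm and Tim\'ar \cite{BST} prove
  a sharper bound.  Such a subgraph therefore has Cheeger constant $O(s^{-1/N})$,
  and part (b) applies with $\alpha=3$.  Finally, Lang and Schlichenmaier \cite{LS}
  show that a homogeneous Hadamard manifold has finite Nagata dimension, which
  means that it has covers as in part (d).  So a net in a symmetric space of
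  noncompact type is fragile with $\alpha=1$, and (iii) follows.
\end{proof}

\end{document}
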